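\documentclass[12pt, draftcls, onecolumn]{IEEEtran}
\usepackage{cite,amsmath,amssymb}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{The Capacity of Multicast Tree Networks\\ Is Not Computable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we show that no computable formula gives the capacity of the multicast tree networks of Lee and Chung, whose single-letter bounds meet when the destinations lie in disjoint subtrees. For one fixed tree with ten destinations and a single noisy link, it is undecidable whether the capacity equals the logarithm of the size of the source alphabet or is smaller by a prescribed number of bits. Hence every computable expression, including each of the two known bounds, misses the capacity by an arbitrarily large amount on some network with this topology. For achievability, we turn a finite system of permutations into a code for the noisy relay. For the converse, we prove a rigidity lemma that recovers such a system from any nearly optimal code. The undecidability then follows from the theorem of Bowen, Chapman, Lubotzky, and Vidick on subgroup tests.
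\end{abstract}

\section{Introduction}\label{sec:introduction}
In this paper, we ask whether the multicast capacity of a discrete memoryless relay network can be computed from its channel law. For noiseless networks it is a minimum cut~\cite{ACLY}. For noisy networks, the decode-and-forward and compress-and-forward strategies of Cover and El Gamal~\cite{CE} and noisy network coding~\cite{NNC} give lower bounds that are tight in special cases. Kang and Ulukus~\cite{KU} found the capacity of a diamond network with one noisy and one noiseless relay. Lee and Chung~\cite{LC} extended this to trees in which every node has at most one noisy child. Their main theorem gives single-letter lower and upper bounds, which differ in whether the compression at a relay may depend on the destination. The bounds coincide for one destination, and more generally when the destinations lie in disjoint subtrees. The capacity for arbitrary destinations was left open.

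Several related problems are known to be undecidable. Li~\cite{Li} proved this for the exact solvability of network coding problems, and K\"uhne and Yashfe~\cite{KY} for membership in the entropy region. Yashfe~\cite{Yashfe} extended the latter result to the closure of that region, which is tied to multi-source network coding by the work of Chan and Grant~\cite{CG}. These results concern exact decisions on instances with a growing number of variables. They do not rule out approximation to any given accuracy; see~\cite{KT} for a recent conjecture in that direction. Approximation is known to be impossible for channels with memory~\cite{EP}. Agarwal~\cite{Agarwal} asked whether the same can happen for memoryless networks, and we know of no earlier answer.

We show that it does happen, within the class of Lee and Chung, on a fixed tree with a single noisy link. Thus the gap in their theorem cannot be closed, or even reduced to a constant, by any computable bounds. We start from the undecidability of subgroup tests~\cite{BCLV,BCV}, which builds on $\mathrm{MIP}^*=\mathrm{RE}$~\cite{MIP}. The main steps are the following.
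\begin{itemize}
\item Achievability: We design a channel on which ten destinations, all wanting the same message, impose eight different decoding demands on the descriptions produced by the noisy relay. The demands are met by describing $B+\pi A$, where $A$ and $B$ are bit strings observed at the relay and $\pi$ is a permutation of the coordinates.
\item Converse: We show that any description that nearly meets the demands behaves like one of this form. Random erasures force the permutation structure, with an error that does not depend on the block length.
\end{itemize}
Encoding a group element by a linear relation between two variables is an idea from~\cite{Li,KY}, and networks that enforce prescribed entropy constraints go back to~\cite{CG}. The rigidity proof uses Han's concavity of subset entropies~\cite{Han} and the device of conditioning on a few random coordinates, due to Montanari~\cite{Montanari} and to Raghavendra and Tan~\cite{RT}.

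Section~\ref{sec:model} describes the tree and an auxiliary source coding problem, and Section~\ref{sec:main} states the results. Sections~\ref{sec:ach} and~\ref{sec:ub} reduce the source coding problem to the capacity problem. Section~\ref{sec:desc} proves that the source coding problem is undecidable, and Section~\ref{sec:conclusion} concludes.

We write $[i:j]=\{i,\ldots,j\}$ and $x_S=(x_i:i\in S)$. Logarithms are to base two, and $h_2$ is the binary entropy function. All random variables take finitely many values. A permutation $\pi$ acts on vectors by $(\pi x)_{\pi(i)}=x_i$. Every $O(\cdot)$ and $o(\cdot)$ bound below is effective: its constant, or its rate of convergence, can be computed from the instance at hand and does not depend on the block length.

\section{Model}\label{sec:model}
A multicast tree network in the sense of~\cite{LC} is a rooted tree whose root, node 1, is the source. Every non-leaf node $k$ has a finite input alphabet $\mathcal X_k$. A child observes the input of its parent either exactly or through a discrete memoryless channel, and each node has at most one child of the second, noisy, kind. Relays use strictly causal encoders. A destination is a set of leaves that decode jointly. The capacity $C$ is the supremum of the rates at which all destinations can recover a uniform message with vanishing average error probability. As the input to an algorithm, a network is given by its alphabets and its rational transition probabilities.

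We use a single tree $\mathsf T$. Node 1 has a noisy child, node 2, and noiseless children $\mathsf s_1,\ldots,\mathsf s_{10}$. Node 2 has noiseless children $\mathsf v_0,\ldots,\mathsf v_8$, and $\mathsf v_0$ has noiseless children $\mathsf m_1,\ldots,\mathsf m_7$. Each of the 26 nodes $\mathsf s_d,\mathsf v_l,\mathsf m_j$ also has one noiseless child that is a leaf. This makes 54 nodes. Let
\begin{align*}
J_d=\{d,7\}\ \text{ for } d\in[1:4],\qquad J_5=\{5\},\quad J_6=\{6\},\quad J_7=\{5,7\},\quad J_8=\{6,7\}.
\end{align*}
Write $V_l$ and $M_j$ for what $\mathsf v_l$ and $\mathsf m_j$ send. Destination $d\in[1:10]$ consists of the leaf of $\mathsf s_d$ and the leaves that receive $U_d$, where
\begin{align}
U_d=(V_d,M_{J_d})\ \text{ for } d\in[1:8],\qquad U_9=(V_1,\ldots,V_8),\qquad U_{10}=(V_0,\ldots,V_8).\label{eq:U}
\end{align}

Fix a channel $p(y|x)$ from $\mathcal X$ to $\mathcal Y$, and positive rational rates $r_d$, $\bar R_l$, and $R_j$ for the nodes $\mathsf s_d$, $\mathsf v_l$, and $\mathsf m_j$. A \emph{scheme} of length $n$ consists of a distribution of $X^n$, functions $V_0,\ldots,V_8$ of the channel output $Y^n$, and functions $M_1,\ldots,M_7$ of $V_0$, such that
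\begin{align}
H(V_l)\le n\bar R_l,\qquad H(M_j)\le nR_j.\label{eq:rates}
\end{align}
Let $C_0$ be the supremum, over all $n$ and all schemes, of the value
\begin{align*}
\frac1n\min\Big\{H(X^n),\ \min_{d\in[1:10]}\big(nr_d+I(X^n;U_d)\big)\Big\}.
\end{align*}
The following lemma is a routine random coding argument, given in Appendix~\ref{app:block}.

\begin{lemma}\label{lem:block}
Let $\tau$ be a positive integer whose product with each rate is an integer. Consider the network on $\mathsf T$ whose noisy link consists of $\tau$ parallel copies of $p(y|x)$, in which $\mathcal X_2=\mathcal Y^\tau$, and in which a node of rate $R$ has $2^{\tau R}$ input symbols. Its capacity is $\tau C_0$.
\end{lemma}

Next we define the source coding problem.

\begin{definition}
A \emph{description problem} consists of a source letter $Z$ uniform on $\F_2^h$, functions $G_1,\ldots,G_8$ of $Z$ with values in $\F_2^g$, and positive rational rates $R_1,\ldots,R_7$. We require that $(G_1,\ldots,G_8)$ determine $Z$ and that each $H(G_d)$ be a given rational number.

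Let $Z^n$ be i.i.d. A \emph{$\delta$-code} of length $n$ consists of random variables $M_1,\ldots,M_7,\Theta$ jointly distributed with $Z^n$, with $\Theta$ independent of $Z^n$, such that
\begin{align*}
H(M_j)\le nR_j\ \text{ for } j\in[1:7],\qquad H(G_d^n|M_{J_d},\Theta)\le n\delta\ \text{ for } d\in[1:8].
\end{align*}
An \emph{exact code} is a $0$-code in which $\Theta$ is constant and each $M_j$ is a function of $Z^n$.
\end{definition}

\section{Main Results}\label{sec:main}
\begin{theorem}\label{thm:main}
There is an algorithm that, given a Turing machine $\mathcal M$ and a positive integer $\Gamma$, outputs a multicast tree network on $\mathsf T$ whose capacity satisfies
\begin{align*}
C&=\log|\mathcal X_1| &&\text{if $\mathcal M$ halts},\\
C&\le\log|\mathcal X_1|-\Gamma &&\text{if $\mathcal M$ does not halt}.
\end{align*}
\end{theorem}

\begin{remark}
The destinations of $\mathsf T$ overlap. This is not the source of the difficulty, since duplicating leaves makes them disjoint without changing the capacity.
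\end{remark}

Call a real function of the network \emph{computable} if some algorithm evaluates it to any requested accuracy.

\begin{corollary}\label{cor:formula}
For every computable function $F$, the difference $|F-C|$ is unbounded over the networks on $\mathsf T$. In particular, this holds for both the lower bound and the upper bound in~\cite[Theorem~1]{LC}.
\end{corollary}
\begin{IEEEproof}
Suppose that $|F-C|\le b$ for an integer $b$. Apply Theorem~\ref{thm:main} with $\Gamma=2b+3$ and evaluate $F$ to within one bit. This decides whether $\mathcal M$ halts, which is impossible. The bounds of~\cite{LC} are iterated maxima and minima of sums and differences of entropies, taken over products of probability simplices of explicitly bounded dimension. They are therefore computable by a grid search.
\end{IEEEproof}

The same argument excludes every single-letter or finite-letter expression of this max--min form with computable cardinality bounds. It does not exclude characterizations with unbounded auxiliary variables, such as the first-order ones in~\cite{LiFO}.

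We deduce Theorem~\ref{thm:main} from the following result, which is proved in Section~\ref{sec:desc}.

\begin{theorem}\label{thm:desc}
There is an algorithm that, given a Turing machine $\mathcal M$, outputs a description problem and a rational $\delta>0$ with the following properties. If $\mathcal M$ halts, the problem has an exact code. Otherwise it has no $\delta$-code of any length.
\end{theorem}

Apart from standard tools of information theory, the only outside result that we need is the following.

\begin{theorem}[Bowen, Chapman, Lubotzky, and Vidick~\cite{BCLV,BCV}]\label{thm:BCLV}
There is an algorithm that, given a Turing machine $\mathcal M$, outputs words $w_1,\ldots,w_r$ in a finitely generated free group, a family $\mathcal D$ of subsets of $[1:r]$, and a rational $\lambda>0$ with the following properties. For an action of the group on a nonempty finite set, call a point $y$ \emph{accepted} if $\{l:w_ly=y\}\in\mathcal D$. If $\mathcal M$ halts, then in some action every point is accepted. Otherwise, in every action at least a fraction $\lambda$ of the points are not accepted.
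\end{theorem}

This is the reduction from tailored games to subgroup tests in~\cite{BCLV}, applied to the games of~\cite[Theorem~1.1]{BCV}. There a test is a distribution on finitely many challenges, each of which inspects finitely many words. We list all these words and let $\mathcal D$ consist of the patterns that pass every challenge of positive probability. This preserves perfect strategies and can only increase the rejection probability.

\section{Achievability}\label{sec:ach}
Fix a description problem and a positive integer $m$. We construct a channel and rates for $\mathsf T$.

\subsubsection{The channel}
Let the \emph{keys} $K_l(u)$, for $l\in[1:8]$ and $u\in[1:m]$, be uniform on $\F_2^g$ and independent of each other and of $Z$. Write $K_l=(K_l(u))_u$, $K=(K_l)_l$, and $Y=(Z,K)$. Thus $Y$ is uniform on its alphabet $\mathcal Y$. Define
\begin{align*}
Q_l(u)=K_l(u)+G_l,\qquad \alpha_l=8+l,
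\end{align*}
and note that $\sum_l\alpha_l=100$. Form a list $F_1,\ldots,F_P$ of functions of $Y$, called \emph{queries}, in which each $K_l(u)$ occurs $m\alpha_l$ times and each $Q_l(u)$ occurs once. Then $P=100m^2+8m$, and each query is uniform on $\F_2^g$.

Let $T\ge 2P$ be a power of two, and let $\mathcal X=[1:T]\times\F_2^g$. On input $(q,x')$, the output is uniform on $\{y:F_q(y)=x'\}$ if $q\le P$, and uniform on $\mathcal Y$ otherwise. Let $p^*(x,y)$ be the joint law under a uniform input. Under $p^*$, the output is uniform, and the backward channel $p^*(x|y)$ is as follows: $q$ is uniform, and $x'$ equals $F_q(y)$ if $q\le P$ and is uniform otherwise.

Informally, a destination gains from knowing $G_l$ only if it also knows the long key $K_l$. This is how different destinations acquire different demands.

\subsubsection{The rates}
Take $R_1,\ldots,R_7$ from the description problem, and let $\bar R_0=h$ and $\bar R_l=mg$ for $l\in[1:8]$. Define
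\begin{align*}
\mu_d=(m\alpha_d+1)g\ \text{ for } d\in[1:8],\qquad \mu_{10}=(100m+8)g,\qquad \mu_9=\mu_{10}-\sum_{l}H(G_l),
\end{align*}
and let $r_d=\log|\mathcal X|-m\mu_d/T$. These rates are rational, and they are positive because $m\mu_d\le Pg$.

\subsubsection{The scheme}
\begin{lemma}\label{lem:ach}
If the description problem has an exact code, then $C_0=\log|\mathcal X|$.
\end{lemma}
\begin{IEEEproof}
Clearly $C_0\le\log|\mathcal X|$. Take an exact code $M_1,\ldots,M_7$ of length $n$. Let $X^n$ be uniform, $V_0=Z^n$, and $V_l=K_l^n$ for $l\in[1:8]$. Then (\ref{eq:rates}) holds. Since the $X_i$ are independent,
\begin{align}
I(X^n;U_d)\ge\sum_{i=1}^nI(X_i;U_d)=\frac1T\sum_{i=1}^n\sum_{q=1}^PI(F_q(Y_i);U_d).\label{eq:ach}
\end{align}
For $d\le 8$, the variable $U_d$ determines $K_d^n$ and $G_d^n$, and hence $m^2\alpha_d+m$ of the queries in every letter. The variable $U_9=K^n$ determines all key queries and gives $g-H(G_l)$ bits about each $Q_l(u)$. The variable $U_{10}$ determines every query. In each case, (\ref{eq:ach}) is at least $nm\mu_d/T$. So the scheme has value $\log|\mathcal X|$.
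\end{IEEEproof}

\section{Upper Bound}\label{sec:ub}
We now show that a scheme of value close to $\log|\mathcal X|$ yields a $\delta$-code. We begin with two lemmas. The first is Marton's coupling inequality, applied for each value of $W$.

\begin{lemma}[Marton~\cite{Marton}]\label{lem:marton}
Let $\xi^n$ and $W$ be jointly distributed, and for each $w$ let $\nu_w$ be a product distribution. If $\E\, D(p_{\xi^n|W}\|\nu_W)\le n\gamma$, then there is a sequence $\tilde\xi^n$, on an extension of the probability space, that has conditional law $\nu_W$ given $W$ and satisfies $\sum_i\Pr(\xi_i\ne\tilde\xi_i)\le n\sqrt\gamma$.
\end{lemma}

We use it together with Fano's inequality. If two sequences over an alphabet of size $b$ differ in at most $n\sqrt\gamma\le n/2$ places on average, then each has entropy at most $n(h_2(\sqrt\gamma)+\sqrt\gamma\log b)$ given the other.

For an i.i.d.\ uniform sequence $Y^n$, write $F_q^n=(F_q(Y_1),\ldots,F_q(Y_n))$ and define
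\begin{align*}
\Psi(U)=\frac1{nm}\sum_{q=1}^PI(F_q^n;U).
\end{align*}

\begin{lemma}\label{lem:sparse}
Given the description problem and $m$, one can compute $T$ and a rational $\gamma>0$ with the following property. If $C_0>\log|\mathcal X|-\gamma$, then for some $n$ there are random variables $V_l$ and $M_j$, jointly distributed with an i.i.d.\ uniform $Y^n$, such that each $M_j$ is a function of $V_0$, the constraints (\ref{eq:rates}) hold, and
\begin{align}
\Psi(U_d)\ge\mu_d-1/m\qquad\text{for all } d\in[1:10].\label{eq:psi}
\end{align}
\end{lemma}

The proof is in Appendix~\ref{app:sparse}. The next lemma is the converse that we need.

\begin{lemma}\label{lem:conv}
Given the description problem and a rational $\delta>0$, one can compute $m$, $T$, and a rational $\gamma>0$ such that $C_0>\log|\mathcal X|-\gamma$ implies the existence of a $\delta$-code.
\end{lemma}
\begin{IEEEproof}
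Take the variables of Lemma~\ref{lem:sparse}. In this proof we divide all information quantities by $n$ and omit the superscript $n$. The constants in $O(\cdot)$ depend only on $g$ and $h$. We have
\begin{align*}
\Psi(U)=\sum_{l,u}\alpha_lI(K_l(u);U)+\frac1m\sum_{l,u}I(Q_l(u);U).
\end{align*}

\emph{Destination 9.} Let $V=(V_1,\ldots,V_8)$ and $\Delta=H(K|V)$. Since $H(V)\le 8mg=H(K)$, we have
\begin{align}
H(V|K)\le\Delta,\qquad H(V)\ge 8mg-\Delta.\label{eq:VK}
\end{align}
As $\alpha_l\ge9$, the first sum in $\Psi(V)$ is at most $100mg-9\Delta$. Also,
\begin{align*}
I(Q_l(u);V)\le I(Q_l(u);K)+H(V|K)\le g-H(G_l)+\Delta.
\end{align*}
Hence $\Psi(V)\le\mu_9-9\Delta+8\Delta$, and (\ref{eq:psi}) gives $\Delta\le1/m$.

\emph{Destination 10.} We have
\begin{align*}
\frac1m\ge\mu_{10}-\Psi(U_{10})\ge\frac1m\sum_{l,u}H(Q_l(u)|V,V_0)\ge\sum_lH(G_l|K,V,V_0)\overset{(a)}{\ge}H(Z|K,V_0)-\Delta,
\end{align*}
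where $(a)$ uses (\ref{eq:VK}) and the fact that the $G_l$ determine $Z$. Therefore $H(V_0|K)\ge I(V_0;Z|K)\ge h-2/m$. Since $H(V_0)\le h$, it follows that
\begin{align}
I(V_0;K)\le2/m.\label{eq:V0K}
\end{align}

\emph{Destinations 1 to 8.} For $d,l\in[1:8]$, let
\begin{align*}
x_{dl}=I(K_l;V_d),\qquad y_{dl}=\frac1m\sum_uI(Q_l(u);U_d)\le g.
\end{align*}
The independence of the keys and (\ref{eq:VK}) give
\begin{subequations}\label{eq:sums}
\begin{align}
\sum_lx_{dl}&\le I(K;V_d)\le mg,\\
\sum_dx_{dl}&\le\sum_dH(V_d)-H(V|K_l)\le 8mg-H(V)+H(K_l)\le mg+\Delta.\label{eq:col}
\end{align}
\end{subequations}
Since $U_d$ is a function of $(V_d,V_0)$, we obtain from (\ref{eq:VK}) and (\ref{eq:V0K}) that
\begin{align*}
\sum_uI(K_l(u);U_d)\le I(K_l;V_d,V_0)\le x_{dl}+I(K,V_d;V_0)\le x_{dl}+3/m.
\end{align*}
Thus (\ref{eq:psi}) implies
\begin{align}
\sum_l\alpha_lx_{dl}+\sum_ly_{dl}\ge\alpha_dmg+g-O(1/m).\label{eq:test}
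\end{align}
In particular, $\sum_l\alpha_lx_{dl}\ge\alpha_dmg-O(1)$. Expanding the square and using (\ref{eq:sums}), we get
\begin{align*}
\sum_{d,l}(\alpha_d-\alpha_l)^2x_{dl}\le\sum_d\alpha_d^2(2mg+\Delta)-2\sum_d\alpha_d\big(\alpha_dmg-O(1)\big)=O(1).
\end{align*}
So $x_{dl}=O(1)$ for $l\ne d$. For fixed $l$, the $Q_l(u)$ are independent functions of $(K_l,Z)$. Hence, for $l\neq d$,
\begin{align*}
y_{dl}\le\frac1mI(K_l,Z;V_d,V_0)\le\frac{x_{dl}+2h}m=O(1/m).
\end{align*}
For $l=d$, we have
\begin{align*}
y_{dd}\le g-H(G_d|K,U_d)\le g-H(G_d|K,M_{J_d})+\Delta.
\end{align*}
Now sum (\ref{eq:test}) over $d$. By (\ref{eq:col}), $\sum_{d,l}\alpha_lx_{dl}\le100(mg+\Delta)$, so the terms of order $m$ cancel and leave
\begin{align*}
\sum_dH(G_d|K,M_{J_d})=O(1/m).
\end{align*}
Choose $m$ so that the right side is at most $\delta$. Then $M_1,\ldots,M_7$ and $\Theta=K^n$ form a $\delta$-code.
\end{IEEEproof}

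\begin{IEEEproof}[Proof of Theorem~\ref{thm:main}]
Compute the description problem and $\delta$ from Theorem~\ref{thm:desc}, and then $m$, $T$, and $\gamma$ from Lemma~\ref{lem:conv}. If $\mathcal M$ halts, then $C_0=\log|\mathcal X|$ by Lemma~\ref{lem:ach}. Otherwise $C_0\le\log|\mathcal X|-\gamma$ by Lemma~\ref{lem:conv}. Output the network of Lemma~\ref{lem:block} for an admissible $\tau\ge\Gamma/\gamma$. Its source alphabet is $\mathcal X^\tau$ and its capacity is $\tau C_0$.
\end{IEEEproof}

\section{Description Problems}\label{sec:desc}
In this section, we prove Theorem~\ref{thm:desc}. We first restate Theorem~\ref{thm:BCLV} in terms of equations.

A \emph{system} consists of a finite set $\Lambda$, a finite set $\mathcal V$ of variables, and a finite list $\mathcal C$ of conditions $(w,I)$. Here $I\subseteq\Lambda$ and
\begin{align}
w=c_\ell\,\sigma_\ell^{\pm1}\,c_{\ell-1}\cdots c_1\,\sigma_1^{\pm1}\,c_0,\qquad \ell\ge1,\label{eq:word}
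\end{align}
where the $\sigma_i\in\mathcal V$ need not be distinct and the constants $c_i$ are permutations of $\Lambda$. Every variable occurs at least once. An \emph{assignment} of size $n$ gives each variable a permutation of $[1:n]\times\Lambda$, on which the constants act through the second coordinate. Its \emph{defect} is
\begin{align*}
\frac1n\sum_{(w,I)\in\mathcal C}\big|\{y\in[1:n]\times I:wy\ne y\}\big|.
\end{align*}

\begin{lemma}\label{lem:system}
Given $\mathcal M$, one can compute a system and a rational $\lambda'>0$ with the following properties. If $\mathcal M$ halts, some assignment has defect zero. Otherwise every assignment has defect at least $\lambda'$.
\end{lemma}

The next lemma is the heart of the converse. If $A$ is uniform on $\F_2^N$ and $B=\pi A$, then observing each of the $2N$ bits independently with probability $1/2$ yields $3N/4$ bits of entropy. The lemma says that, among nearly uniform pairs, only those that behave like a coordinate permutation come close to this value.

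\begin{lemma}[Rigidity]\label{lem:rigid}
Given a rational $\epsilon>0$, one can compute $\delta_0>0$ and $N_0$ with the following property. Let $N\ge N_0$, and let $A,B\in\F_2^N$ and $M$ be jointly distributed. Let $S$ and $S'$ be uniformly random subsets of $[1:N]$, independent of each other and of $(A,B,M)$. Suppose that
\begin{align*}
\min\{H(A|M),H(B|M)\}\ge(1-\delta_0)N,\qquad H(A_S,B_{S'}|M,S,S')\le(3/4+\delta_0)N.
\end{align*}
Then there is a random permutation $\pi$ of $[1:N]$ such that every linear map $L$ on $\F_2^N\times\F_2^N$ satisfies
\begin{align*}
H(L(A,B)|M)\ge\E\rank\big(x\mapsto L(x,\pi x)\big)-\epsilon N.
\end{align*}
\end{lemma}

These two lemmas are proved in Appendices~\ref{app:system} and~\ref{app:rigid}.

\subsubsection{Construction}
Take the system of Lemma~\ref{lem:system}. Let $\mathcal E$ be the set of all occurrences of variables in its conditions, and let $k=|\mathcal E||\Lambda|$. Choose one occurrence $e(\sigma)$ of each variable $\sigma$, and choose distinct dyadic rationals $p_e\in(0,1)$ for $e\in\mathcal E$.

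The source letter is $Z=(a,b,\xi)$. Here $a=(a_e)_{e\in\mathcal E}$ and $b=(b_e)_{e\in\mathcal E}$, with $a_e,b_e\in\F_2^\Lambda$, and $\xi$ is a string of uniform bits that makes the random choices below. Define four linear maps of $(a,b)$.
\begin{itemize}
\item $L_1$ keeps each bit independently with probability $1/2$ and sets the others to zero.
\item $L_2$ does the same, with probability $p_e$ for the bits of $a_e$ and $b_e$.
\item $L_3$ outputs $a_e+a_{e(\sigma)}$ and $b_e+b_{e(\sigma)}$ for each variable $\sigma$ and each occurrence $e\ne e(\sigma)$ of it.
\item $L_4$ has the following outputs for each condition $(w,I)$, with $w$ as in (\ref{eq:word}). Let $e$ be the occurrence $\sigma_i^{\pm1}$. Set $(\mathrm{in}_i,\mathrm{out}_i)=(a_e,b_e)$ if the exponent is $+1$, and $(\mathrm{in}_i,\mathrm{out}_i)=(b_e,a_e)$ otherwise. The outputs are $\mathrm{in}_{i+1}+c_i\mathrm{out}_i$ for $1\le i<\ell$, and the coordinates in $I$ of $c_\ell\mathrm{out}_\ell+c_0^{-1}\mathrm{in}_1$.
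\end{itemize}
The demands, padded with zeros to a common length, are
\begin{align*}
G_t=(\xi,L_t(a,b))\ \text{ for } t\in[1:4],\qquad G_5=a,\qquad G_6=b,\qquad G_7=G_8=(a,b).
\end{align*}
They determine $Z$, and their entropies are rational numbers that can be computed. The rates are $R_5=R_6=R_7=k$ and $R_t=H(\xi)+\beta_t$ for $t\in[1:4]$, where
\begin{align*}
\beta_1=\frac{3k}4,\quad \beta_2=|\Lambda|\sum_e(2p_e-p_e^2),\quad \beta_3=|\Lambda|(|\mathcal E|-|\mathcal V|),\quad \beta_4=|\Lambda|(|\mathcal E|-|\mathcal C|).
\end{align*}

\subsubsection{Ranks}
For block length $n$, let $N=nk$, $A=a^n$, and $B=b^n$, and apply the maps $L_t$ letter by letter. The coordinates of $A$, and those of $B$, form the set $[1:n]\times\mathcal E\times\Lambda$, which has one \emph{block} for each $e$. For a permutation $\pi$ of this set, let $\rk_t(\pi)$ be the rank of $x\mapsto L_t(x,\pi x)$, averaged over $\xi^n$. Write $p_y=p_e$ for $y$ in block $e$. Then
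\begin{align}
\rk_1(\pi)=n\beta_1,\qquad \rk_2(\pi)=\sum_y(p_y+p_{\pi y}-p_yp_{\pi y})=n\beta_2+\frac12\sum_y(p_y-p_{\pi y})^2.\label{eq:rk12}
\end{align}
Suppose now that $\pi$ preserves the blocks and acts as $\pi_e$ on block $e$. Let $w(\pi)$ be the word $w$ with $\pi_e$ substituted for each occurrence $e$. Then
\begin{subequations}\label{eq:rk34}
\begin{align}
\rk_3(\pi)&=n\beta_3+\sum_{\sigma\in\mathcal V}\rank\big(x\mapsto(\pi_ex+\pi_{e(\sigma)}x)_{e\text{ an occurrence of }\sigma}\big),\\
\rk_4(\pi)&=n\beta_4+\sum_{(w,I)\in\mathcal C}\rank\big(x\mapsto(w(\pi)x+x)_{[1:n]\times I}\big).
\end{align}
\end{subequations}
Indeed, the outputs $a_e+a_{e(\sigma)}$ of $L_3$ are $n\beta_3$ independent linear forms. Their kernel has one free vector $x$ for each variable, and the remaining outputs restrict to the displayed map. Likewise, the outputs $\mathrm{in}_{i+1}+c_i\mathrm{out}_i$ of $L_4$ are $n\beta_4$ independent forms. Their kernel has one free vector $x=c_0^{-1}\mathrm{in}_1$ for each condition, and on it $c_\ell\mathrm{out}_\ell=w(\pi)x$.

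We also need the following fact. For permutations $\pi',\pi''$ and a set $\mathcal I$ of coordinates,
\begin{align}
\rank\big(x\mapsto(\pi'x+\pi''x)_{\mathcal I}\big)\ge\tfrac12\big|\{y\in \mathcal I:\pi'^{-1}y\ne\pi''^{-1}y\}\big|.\label{eq:half}
\end{align}
To see this, view the nonzero rows as the edges of a loopless multigraph. All degrees are at most two, so a spanning forest contains at least half of the edges.

\subsubsection{The halting case}
Take an assignment of defect zero, and let $\pi_e$ be the permutation assigned to the variable at occurrence $e$. By (\ref{eq:rk12}) and (\ref{eq:rk34}), $\rk_t(\pi)=n\beta_t$ for all $t$. Set
\begin{align*}
M_5=A,\qquad M_6=B,\qquad M_7=B+\pi A,\qquad M_t=(\xi^n,L_t(A,\pi A))\ \text{ for } t\in[1:4].
\end{align*}
Then $H(M_j)=nR_j$ for all $j$. Since $L_t(A,B)=L_t(A,\pi A)+L_t(0,M_7)$, the first four demands are met. The last four are met trivially, so this is an exact code.

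\subsubsection{The non-halting case}
Take a $\delta$-code. We construct an assignment of defect $o(1)$ as $\delta\to0$. By repeating the code independently, we may assume that $n$ is as large as Lemma~\ref{lem:rigid} requires.

Since $H(M_5)\le N$ and $H(A|M_5,\Theta)\le n\delta$, we have $H(M_5|A,\Theta)\le n\delta$. Demand 7 then gives $H(B|A,M_7,\Theta)\le2n\delta$, that is, $I(M_7;B|A,\Theta)\ge N-2n\delta$. Since $H(M_7)\le N$, the chain rule yields
\begin{align*}
I(M_7;A|\Theta)+H(M_7|A,B,\Theta)\le2n\delta.
\end{align*}
Demands 6 and 8 give the same inequality with $A$ and $B$ exchanged. So $M=(M_7,\Theta)$ satisfies
\begin{align*}
\min\{H(A|M),H(B|M)\}\ge N-2n\delta,\qquad I(\xi^n;A,B,M)\le2n\delta.
\end{align*}
For $t\in[1:4]$, demand $t$ gives $H(G_t^n|M)\le n(R_t+\delta)$. By Lemma~\ref{lem:marton}, we can replace $\xi^n$ with a uniform sequence independent of $(A,B,M)$, changing $o(n)$ letters on average. By Fano's inequality, this changes $H(G_t^n|M)$ by $o(n)$. After the replacement,
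\begin{align}
H(L_t(A,B)|M,\xi^n)\le n(\beta_t+o(1))\qquad\text{for } t\in[1:4].\label{eq:Lt}
\end{align}

The case $t=1$ is the remaining hypothesis of Lemma~\ref{lem:rigid}. Apply the lemma to the map $L_t$ given by each value of $\xi^n$, and average. We obtain a random permutation $\pi$ with
\begin{align*}
\E\rk_t(\pi)\le n(\beta_t+o(1))\qquad\text{for } t=2,3,4.
\end{align*}
By (\ref{eq:rk12}), $\pi$ sends only $o(n)$ points to a different block on average. Redefine $\pi$ at those points so that it preserves the blocks. Each rank changes by at most the number of redefined points.

The sums in (\ref{eq:rk34}) are now nonnegative and have expectation $o(n)$. Fix a value of $\pi$ for which both are $o(n)$. By (\ref{eq:half}), $\pi_e$ and $\pi_{e(\sigma)}$ differ at $o(n)$ points for each occurrence $e$ of $\sigma$, and $w(\pi)$ moves $o(n)$ points of $[1:n]\times I$ for each condition $(w,I)$. Hence the assignment $\sigma\mapsto\pi_{e(\sigma)}$ has defect $o(1)$.

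All these bounds are effective, so we can compute a rational $\delta>0$ for which the defect is less than $\lambda'$. If $\mathcal M$ does not halt, Lemma~\ref{lem:system} shows that no $\delta$-code exists. This proves Theorem~\ref{thm:desc}.

\section{Conclusion}\label{sec:conclusion}
We showed that the capacity of multicast tree networks cannot be approximated by any algorithm, even on a fixed tree with one noisy link and even up to an additive constant. The single-letter capacity formula of~\cite{LC} therefore has no computable extension to the whole class. The proof rests on the fact that memoryless erasures can force a code to behave like a permutation of coordinates.

Two questions are not settled here. The capacity is computable for one destination~\cite{LC} and not for ten, and we do not know what happens for two to nine destinations. Also, our result concerns the capacity as a function of the network. It does not exhibit a single network whose capacity is a noncomputable real number.

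\appendices

\section{Proof of Lemma~\ref{lem:block}}\label{app:block}
Independent repetition does not change the value of a scheme, so in the definition of $C_0$ we may restrict to lengths divisible by $\tau$. It therefore suffices to treat $\tau=1$.

For the converse, take a code of length $n$ and rate $R$, and let $V_l$ and $M_j$ be the sequences sent by $\mathsf v_l$ and $\mathsf m_j$. They form a scheme. All observations depend on the message only through $X^n$, and $\mathsf s_d$ sends at most $nr_d$ bits. By Fano's inequality, $n(R-\epsilon_n)$ is at most $H(X^n)$ and at most $nr_d+I(X^n;U_d)$ for each $d$, where $\epsilon_n\to0$.

For achievability, fix a scheme of length $n$, a rate $R$ below its value, and $\epsilon>0$. Draw $2^{bnR}$ codewords, each consisting of $b$ independent copies of $X^n$, and let $b\to\infty$. Since $nR<H(X^n)$, with high probability no other message shares the transmitted codeword. So $\mathsf s_d$ learns the message, and it sends a random bin index of $bnr_d$ bits.

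Node 2 forwards its observation. Node $\mathsf v_l$ computes its $b$ samples of $V_l$ and compresses them losslessly. Node $\mathsf m_j$ recovers the samples of $V_0$ and does the same with $M_j$. Averaged over the codebook, the samples are i.i.d. So by (\ref{eq:rates}) they fit into $(1+\epsilon)bn$ channel uses with high probability.

Destination $d$ looks for the unique message that lies in the announced bin and whose codeword is jointly typical with the samples of $U_d$. By the packing lemma~\cite{EK}, it succeeds with high probability because $nR<nr_d+I(X^n;U_d)$. Pipelining many such blocks makes the relaying delay negligible. Hence every rate below $R/(1+\epsilon)$ is achievable.

\section{Proof of Lemma~\ref{lem:sparse}}\label{app:sparse}
Let $\gamma\le1/4$, and take a scheme of value greater than $\log|\mathcal X|-\gamma$. Then
\begin{align*}
D\big(p_{X^nY^n}\|(p^*)^n\big)=n\log|\mathcal X|-H(X^n)\le n\gamma,\qquad I(X^n;U_d)\ge n(m\mu_d/T-\gamma).
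\end{align*}
By the chain rule for divergence, Lemma~\ref{lem:marton} applies in two ways. It gives a sequence $\tilde X^n$ close to $X^n$ whose conditional law given $Y^n$ is $\prod_ip^*(\tilde x_i|y_i)$. It also gives an i.i.d.\ uniform sequence $\tilde Y^n$ close to $Y^n$. Let $\gamma'=h_2(\sqrt\gamma)+\sqrt\gamma\log(|\mathcal X||\mathcal Y|)$, and write $\tilde F_q^n$ for the sequence $(F_q(\tilde Y_i))_i$. Fano's inequality gives
\begin{align*}
H(X^n|\tilde X^n)\le n\gamma',\qquad H(\tilde F_q^n|F_q^n)\le n\gamma'.
\end{align*}

Let $O_i=\tilde X_i$ if the first component of $\tilde X_i$ is at most $P$, and let $O_i$ be a blank otherwise. Then $H(O^n)\le n\zeta$, where
\begin{align*}
\zeta=h_2(P/T)+(P/T)(\log P+g).
\end{align*}
Since $U_d$ is a function of $Y^n$, we have
\begin{align*}
I(X^n;U_d)-n\gamma'&\le\sum_i\big[\log|\mathcal X|-H(\tilde X_i|U_d,\tilde X^{i-1})\big]\\
&\overset{(a)}{=}\frac1T\sum_{q=1}^P\sum_i\big[g-H(F_q(Y_i)|U_d,O^{i-1})\big]\\
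&\le\frac1T\sum_{q=1}^P\big[ng-H(F_q^n|U_d,O^n)\big]\\
&\overset{(b)}{\le}\frac1T\sum_{q=1}^P\big[I(\tilde F_q^n;U_d)+n\gamma'+n\zeta\big].
\end{align*}
Step $(a)$ uses the form of the backward channel: the first component of $\tilde X_i$ is uniform and independent of $(Y^n,\tilde X^{i-1})$, and $\tilde X^{i-1}$ is independent of $Y^n$ given $O^{i-1}$. Step $(b)$ uses $H(\tilde F_q^n)=ng$ and the bounds above.

Hence, with $\Psi$ computed from $\tilde Y^n$,
\begin{align*}
\Psi(U_d)\ge\mu_d-\frac{P\zeta+T\gamma+(T+P)\gamma'}m.
\end{align*}
First choose $T$ so large that $P\zeta\le1/2$. Then choose $\gamma$ so small that $T\gamma+(T+P)\gamma'\le1/2$. The lemma follows with $\tilde Y^n$ in place of $Y^n$.

\section{Proof of Lemma~\ref{lem:system}}\label{app:system}
Take $w_1,\ldots,w_r$, $\mathcal D$, and $\lambda$ from Theorem~\ref{thm:BCLV}, and let $w_0$ be the empty word. We may assume that $r\ge1$ and $\mathcal D\neq\emptyset$. Indeed, an empty word can always be added to the list, and a test with $\mathcal D=\emptyset$ can be replaced by the test that asks the empty word to move the point. Let $q=2r+1$ and
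\begin{align*}
\mathcal J=\big\{j=(j_0,\ldots,j_r)\in\mathbb Z_q^{r+1}:\{l\in[1:r]:j_l=j_0\}\in\mathcal D\big\}.
\end{align*}

Consider an action on $\Omega=[1:n]\times\mathbb Z_q$, together with one further permutation $\kappa$ of $\Omega$. Let $\theta(i,u)=(i,u+1)$. For $j\in\mathcal J$, define the words
\begin{align*}
u_{j,l}=w_l^{-1}\theta^{-j_l}\kappa\,w_l\ \text{ for } l\in[0:r],\qquad
u_{j,r+l}=\begin{cases}w_l&\text{if } j_l=j_0\\ w_0&\text{otherwise}\end{cases}\ \text{ for } l\in[1:r].
\end{align*}
Say that $y\in\Omega$ has \emph{type} $j$ if it is fixed by $u_{j,0},\ldots,u_{j,2r}$. We make three observations.
\begin{itemize}
\item A point has at most one type, since the equation $\kappa w_ly=\theta^{j_l}w_ly$ determines $j_l$.
\item A point that has a type is accepted. If $j_l=j_0$, then $w_ly=y$ by the definition of $u_{j,r+l}$. Conversely, if $w_ly=y$, then $\theta^{j_l}y=\kappa y=\theta^{j_0}y$, so $j_l=j_0$.
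\item If $\mathcal M$ halts, we can arrange that every point has a type. Take an action on $[1:n]$ in which every point is accepted. The graph that joins $i$ to each $w_li\ne i$ has degree at most $2r$, so it has a proper coloring $\chi:[1:n]\to\mathbb Z_q$. Let the generators act on the first coordinate of $\Omega$, and let $\kappa(i,u)=(i,u+\chi(i))$. Then $(i,u)$ has type $(\chi(w_0i),\ldots,\chi(w_ri))$.
\end{itemize}

Let $\Lambda=\mathbb Z_q\times\mathcal J$, so that $[1:n]\times\Lambda$ is the union of the slices $\Omega\times\{j\}$. Fix $j^*\in\mathcal J$. Regard $\theta$ as a constant that acts only on slice $j^*$, and let $c_j$ be the constant that exchanges slices $j$ and $j^*$. The variables are the generators, $\kappa$, and a new variable $\psi$. The conditions are the following.
\begin{enumerate}
\item[(i)] Each generator and $\kappa$ fix every point outside slice $j^*$.
\item[(ii)] For each $l\in[0:2r]$, the word $\psi^{-1}\big(\prod_{j\in\mathcal J}c_ju_{j,l}c_j\big)\psi$ fixes every point of slice $j^*$.
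\end{enumerate}
When (i) holds, the product in (ii) maps $(y,j)$ to $(u_{j,l}y,j)$. So (ii) says that $\psi$ maps slice $j^*$ into the set of pairs $(y,j)$ such that $y$ has type $j$. If $\mathcal M$ halts, the third observation gives $|\Omega|$ such pairs, and hence an assignment of defect zero.

Conversely, take an assignment of defect $D$. Changing each generator and $\kappa$ at no more than $2Dn$ points makes (i) hold exactly, after which (ii) fails at $O(Dn)$ points. So there are at least $qn-O(Dn)$ pairs $(y,j)$ such that $y$ has type $j$. By the first two observations, all but $O(Dn)$ points of $\Omega$ are accepted. If $\mathcal M$ does not halt, this forces $\lambda q\le O(D)$, which gives $\lambda'$.

\section{Proof of Lemma~\ref{lem:rigid}}\label{app:rigid}
Let $\eta>0$ be small, and let $\delta_0=\eta^{11}$ and $N\ge1/\eta$. In this appendix the constants in $O(\cdot)$ are absolute, and $o(\cdot)$ refers to $\eta\to0$.

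\subsubsection{The entropy of random subsets}
For $s,t\in[0:N]$, let $S$ and $S'$ now be independent uniform subsets of sizes $s$ and $t$, and put
\begin{align*}
f(s,t)=H(A_S,B_{S'}|M,S,S'),\qquad \omega=(M,S,S',A_S,B_{S'}).
\end{align*}
Write $H_\omega$, $I_\omega$, and $\E_\omega$ for quantities computed under the conditional law given the value of $\omega$. Adding random coordinates to $S$ and $S'$ shows that
\begin{subequations}
\begin{align}
2f(s+1,t)-f(s,t)-f(s+2,t)&=\frac{\E\sum_{i\ne i'}I_\omega(A_i;A_{i'})}{(N-s)(N-s-1)},\label{eq:ss}\\
f(s+1,t)+f(s,t+1)-f(s,t)-f(s+1,t+1)&=\frac{\E\sum_{i,j}I_\omega(A_i;B_j)}{(N-s)(N-t)}.\label{eq:st}
\end{align}
\end{subequations}
By (\ref{eq:ss}) and its counterpart for $B$, the function $f$ is concave in each argument.

Let $f_0(s,t)=s+t-st/N$. Since $f(0,0)=0$ and $f\ge(1-\delta_0)N$ at the other three corners, concavity gives $f\ge(1-\delta_0)f_0$. So $\phi=f-f_0+\delta_0N$ is nonnegative and concave in each argument, and therefore
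\begin{align*}
\phi(s,t)\ge\frac{s(N-s)}{N^2}\cdot\frac{t(N-t)}{N^2}\cdot\max\phi.
\end{align*}
Average this over independent binomial $(N,1/2)$ values of $s$ and $t$. Each fraction has mean at least $1/8$. The mean of $f_0$ is $3N/4$, so the mean of $\phi$ is at most $2\delta_0N$ by hypothesis. Hence
\begin{align}
|f-f_0|\le128\,\delta_0N\quad\text{everywhere}.\label{eq:close}
\end{align}

\subsubsection{Conditioning on a few coordinates}
Let $\ell=\lceil\eta N\rceil$, and from now on choose $(s,t)$ uniformly from $[\ell:2\ell-1]^2$. The left side of (\ref{eq:st}) telescopes over this square. By (\ref{eq:close}), its sum is $\ell^2/N+O(\delta_0N)$, so
\begin{align}
\E\sum_{i,j}I_\omega(A_i;B_j)\ge(1-O(\eta))N.\label{eq:cross}
\end{align}
For fixed $t$, the left side of (\ref{eq:ss}) telescopes over $s$. By concavity and (\ref{eq:close}), its sum is at most
\begin{align*}
\frac{f(\ell,t)-f(0,t)}\ell-\frac{f(3\ell,t)-f(2\ell,t)}\ell=O(\delta_0N/\ell).
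\end{align*}
Hence
\begin{align}
\E\sum_{i\ne i'}I_\omega(A_i;A_{i'})=O(\eta^9)N.\label{eq:within}
\end{align}
Since at most $4\ell$ bits are revealed, we also have
\begin{align}
\E\sum_i(1-H_\omega(A_i))\le N-H(A|\omega)=O(\eta)N.\label{eq:bias}
\end{align}
The bounds (\ref{eq:within}) and (\ref{eq:bias}) hold for $B$ as well.

\subsubsection{Removing nearly constant bits}
Call a bit \emph{frozen} if its entropy $H_\omega$ is at most $\eta^2$. Fix $i$ and $S$, and reveal the bits of $B$ in random order. Let $\omega_t$ be the value of $\omega$ after $t$ of them, and let $e_t=H_{\omega_t}(A_i)$. Then $e_t$ is a supermartingale, with conditional expected decrement $\frac1{N-t}\sum_jI_{\omega_t}(A_i;B_j)$. The process $\min\{e_t,\eta^2\}$ is also a supermartingale, and whenever $e_t\le\eta^2$ its conditional expected decrement is at least that of $e_t$. Its total expected decrement is at most $\eta^2$. Therefore
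\begin{align*}
\sum_t\E\Big[\mathbf 1\{e_t\le\eta^2\}\sum_jI_{\omega_t}(A_i;B_j)\Big]\le\eta^2N.
\end{align*}
Divide by $\ell$ and sum over $i$. We find that the pairs with $A_i$ frozen contribute at most $\eta N$ to (\ref{eq:cross}). The same holds for the pairs with $B_j$ frozen. We discard all frozen bits.

\subsubsection{Correlations}
Given $\omega$, normalize the remaining variables $(-1)^{A_i}$ and $(-1)^{B_j}$ to have mean zero and variance one, and call them $\hat A_i$ and $\hat B_j$. Let $\rho_{ij}=\E_\omega\hat A_i\hat B_j$. Since $h_2(p)\le2\sqrt{p(1-p)}$, the variances before normalization exceed $\eta^4$. Pinsker's inequality thus gives $(\E_\omega\hat A_i\hat A_{i'})^2\le2\eta^{-8}I_\omega(A_i;A_{i'})$, and (\ref{eq:within}) yields
\begin{align}
\E\sum_{i\ne i'}(\E_\omega\hat A_i\hat A_{i'})^2=O(\eta)N.\label{eq:gram}
\end{align}
The same holds for $B$. Let $\mathcal A$ and $\mathcal B$ be sets of remaining bits, possibly depending on $\omega$. Apply the Cauchy--Schwarz inequality to the tensors $\sum_{i\in\mathcal A}\hat A_i\otimes\hat A_i$ and $\sum_{j\in\mathcal B}\hat B_j\otimes\hat B_j$, and then to the expectation over $\omega$. This gives
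\begin{align}
\E\sum_{i\in\mathcal A,\,j\in\mathcal B}\rho_{ij}^2\le\big(\E|\mathcal A|+O(\eta)N\big)^{1/2}\big(\E|\mathcal B|+O(\eta)N\big)^{1/2}.\label{eq:cs}
\end{align}

Call a remaining bit $A_i$ \emph{regular} if $|\E_\omega(-1)^{A_i}|\le\eta^{1/4}$ and $|\E_\omega\hat A_i\hat A_{i'}|<0.8$ for every other remaining bit $A_{i'}$. Define regular bits of $B$ in the same way. By (\ref{eq:bias}), Pinsker's inequality, and (\ref{eq:gram}), the expected number of remaining bits that are not regular is $O(\eta^{1/2})N$.

For two bits, the joint law has density $1+\rho_{ij}\hat A_i\hat B_j$ with respect to the product of the marginals. In particular, $I_\omega(A_i;B_j)\le\rho_{ij}^2\log e$. So by (\ref{eq:cs}), the pairs with an irregular member contribute $O(\eta^{1/4})N$ to (\ref{eq:cross}). Writing $\sum'$ for a sum over pairs of regular bits, we conclude that
\begin{align}
\E{\sum}'I_\omega(A_i;B_j)\ge(1-o(1))N,\qquad \E{\sum}'\rho_{ij}^2\le(1+o(1))N.\label{eq:two}
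\end{align}

\subsubsection{The matching}
The function
\begin{align*}
\varphi(y)=\frac{(1+y)\ln(1+y)-y}{y^2\ln2}
\end{align*}
extends continuously to $[-1,2]$, with a computable modulus of continuity. For a regular pair with correlation $\rho$, the density above shows that $I_\omega(A_i;B_j)$ is the mean of $\rho^2v^2\varphi(\rho v)$, where $v=\hat A_i\hat B_j$ is taken under the product of the marginals. Under that law, $v=\pm1+o(1)$, and each sign has probability $1/2+o(1)$. Also,
\begin{align*}
\frac{\varphi(\rho)+\varphi(-\rho)}2=\frac1{\ln2}\sum_{k\ge1}\frac{\rho^{2k-2}}{2k(2k-1)}\le1-\frac{1-\rho^2}9,
\end{align*}
because the expression equals 1 at $\rho=1$ and its second term is $\rho^2/(12\ln2)$. Hence
\begin{align*}
I_\omega(A_i;B_j)\le\rho^2\Big(1+o(1)-\frac{1-\rho^2}9\Big).
\end{align*}
Combining this with (\ref{eq:two}), we obtain
\begin{align}
\E{\sum}'\rho_{ij}^2\ge(1-o(1))N,\qquad \E{\sum}'\rho_{ij}^2(1-\rho_{ij}^2)=o(N).\label{eq:final}
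\end{align}

Let $\mathcal P$ be the set of regular pairs with $\rho_{ij}^2\ge0.9$. If two such pairs shared a bit, their other two bits would have correlation at least $2(0.9)-1=0.8$ in absolute value, contrary to regularity. So $\mathcal P$ is a matching. By (\ref{eq:final}),
\begin{align*}
\E|\mathcal P|\ge(1-o(1))N,\qquad \E\sum_{(i,j)\in\mathcal P}(1-|\rho_{ij}|)=o(N).
\end{align*}
For $(i,j)\in\mathcal P$ we have $|\E_\omega(-1)^{A_i+B_j}|\ge|\rho_{ij}|-2\eta^{1/2}$. Let $z_j$ be the more likely value of $A_i+B_j$, and let $z_j=0$ for unmatched $j$. Extend $\mathcal P$ to a permutation $\pi$ with $\pi(i)=j$ on $\mathcal P$. Both $\pi$ and $z$ are functions of $\omega$.

The vector $W=B+\pi A+z$ has expected Hamming weight $o(N)$, so $H(W)=o(N)$. By (\ref{eq:bias}), it follows that $H(A|\omega,W)\ge(1-o(1))N$. Given $(\omega,W)$, the vector $L(A,B)$ differs from $L(A,\pi A)$ by a constant. A linear map of rank $r$ on $\F_2^N$ loses at most $N-r$ bits of entropy. Therefore
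\begin{align*}
H(L(A,B)|M)\ge H(L(A,\pi A)|\omega,W)\ge\E\rank\big(x\mapsto L(x,\pi x)\big)-o(N).
\end{align*}
Choosing $\eta$ so that the last term is at most $\epsilon N$ completes the proof.

\end{document}
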